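# Non-uniqueness of Leray–Hopf solutions of the three-dimensional viscous primitive equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lions, Temam and Wang constructed global finite-energy weak solutions of the viscous primitive equations in 1992. Their uniqueness was recently proved in two dimensions and has remained open in three. We show that it fails in three dimensions, without forcing, for no-slip and stress-free walls, and for a dense set of initial data. Our solutions satisfy the energy equality and obey $\|v(t)\|_{L^\infty}\lesssim t^{-\gamma}$ for any prescribed $\gamma>1/4$. We also prove uniqueness under this bound when $\gamma<1/4$, so the exponent is sharp.

## 1. Introduction

Let $\Omega=\mathbb T^2\times(0,1)$, with coordinates $(x,z)$, where $\mathbb T^2$ is a square torus of any fixed period. The operators $\nabla$, $\operatorname{div}$ and $\Delta_x$ act on $x$ only, while $\nabla_{x,z}$ and $\Delta$ act on all three variables. For $\mathbb R^2$-valued fields put
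$$If=\int_0^z f\,dz',\qquad w[f]=-\operatorname{div}If,\qquad N(f,g)=f\cdot\nabla g+w[f]\,\partial_zg .$$
The primitive equations for the horizontal velocity $v$ are
$$\partial_tv-\Delta v+N(v,v)+\nabla p=0,\qquad \partial_zp=0,\qquad \operatorname{div}\int_0^1v\,dz=0. \tag{PE}$$
On each wall, $z=0$ and $z=1$, we impose either $v=0$ (no-slip) or $\partial_zv=0$ (stress-free). All four combinations are allowed.

Let $H=\{v\in L^2(\Omega)^2:\operatorname{div}\int_0^1v\,dz=0\}$. Let $H^1_\sigma$ consist of the fields in $H\cap H^1$ that vanish on the no-slip walls. A *Leray–Hopf solution* is a field $v\in C_w([0,\infty);H)\cap L^2_{loc}([0,\infty);H^1_\sigma)$ that satisfies (PE) against smooth test fields with values in $H^1_\sigma$, and obeys
$$\|v(t)\|_{L^2}^2+2\int_0^t\|\nabla_{x,z}v\|_{L^2}^2\,ds\le\|v(0)\|_{L^2}^2 .$$
A solution is *strong* if it lies in $L^2_tH^2\cap H^1_tL^2$ locally in time.

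### Previous results

Leray–Hopf solutions exist for all data in $H$ [LTW]. Every datum in $H^1_\sigma$ has a unique global strong solution. This is due to Cao and Titi [CT]; see [KZ, HK] for no-slip walls and [GGHHK] for all four boundary conditions.

In three dimensions, uniqueness of weak solutions was known only under additional hypotheses:

- $\partial_zv_0\in L^2$ [TM, Ju];
- continuous data [KPRZ];
- small $L^\infty$ perturbations of data with $v_0\in L^6$ and $\partial_zv_0\in L^2$ [LT];
- anisotropic Besov conditions on the solution [BI].

Li, Liu, Titi and Wang [LLTW] recently proved unconditional uniqueness in two dimensions with stress-free walls. In the other direction, Boutros, Markfelder and Titi [BMT] obtained non-unique generalised weak solutions by convex integration, but these are not Leray–Hopf solutions.

### New results

**Theorem 1.** *Let $2\le q<4$ and $\gamma>1/4$. Let $u_0\in C^\infty(\overline\Omega)\cap H$ satisfy the boundary conditions. There is a datum $v_0\in H$, smooth away from one point and with*
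$$\|v_0-u_0\|_{L^q}+\|w[v_0-u_0]\|_{L^q}$$
*as small as we please, from which (PE) has a two-parameter family of Leray–Hopf solutions. They have the following properties.*

1. *Each lies in $C([0,\infty);H)$, is strong for $t>0$, and satisfies the energy equality.*
2. *For some $T>0$, each satisfies $\|v(t)\|_{L^\infty}\le Ct^{-\gamma}$ on $(0,T)$ and $(v,w[v])\in L^2(0,T;L^\infty)$.*
3. *No two of them coincide on any interval $(0,\tau)$.*

In particular, the data with non-unique Leray–Hopf solutions are dense in $H$.

**Theorem 2.** *Let $u,v$ be Leray–Hopf solutions with the same datum. If $\|u(t)\|_{L^\infty}+\|v(t)\|_{L^\infty}\le Ct^{-\gamma}$ on $(0,T)$ for some $\gamma<1/4$, then $u=v$ on $[0,T]$.*

We do not treat the endpoint $\gamma=1/4$.

For the Navier–Stokes equations, Leray–Hopf non-uniqueness was shown with forcing in [ABC] and without forcing in [HWY, HQSZ]. Theorem 1 describes a different phenomenon: its solutions lie in the Prodi–Serrin class $L^2_tL^\infty$, where Navier–Stokes solutions are unique.

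The theorem also limits the hydrostatic approximation. Consider the scaled Navier–Stokes equations with aspect ratio $\delta$ and two no-slip walls:
$$\begin{gathered}\partial_tv-\Delta v+v\cdot\nabla v+w\partial_zv+\nabla p=0,\qquad \operatorname{div}v+\partial_zw=0,\\ \delta^2(\partial_tw-\Delta w+v\cdot\nabla w+w\partial_zw)+\partial_zp=0 .\end{gathered}\tag{NS$_\delta$}$$
Furukawa, Giga and Kashiwabara [FGK] proved convergence to (PE) for regular data. For finite-energy data, the compactness method of Azérad and Guillén [AG] gives convergence along subsequences. The passage to subsequences cannot be avoided in general.

**Corollary 3.** *Let both walls be no-slip, and let $v$ be any of the solutions in Theorem 1. There are $\delta_k\to0$ and strong solutions $(v_k,w_k)$ of (NS$_{\delta_k}$) on $(0,1)$ such that $(v_k(0),\delta_kw_k(0))\to(v_0,0)$ in $L^2$ and $v_k\to v$ in $C([0,1];L^2)$.*

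### The mechanism

The datum is a sum of vertically oscillating flows in disjoint slabs that accumulate at $z=0$. In a hydrostatic flow, vertical velocity created in one slab is felt instantly in the slabs above it.

In each slab a short-lived flow $B$ converts the incoming vertical velocity into oscillating horizontal momentum. A longer-lived flow $a$, a quarter period out of phase, converts this momentum into a non-oscillating divergent flow. That flow produces a new vertical velocity on a larger horizontal scale.

The gain is proportional to the number of oscillations in the slab. It can therefore be large while the local Reynolds number tends to zero. This makes the construction perturbative and reduces the linearised problem to iterating a $2\times2$ matrix.

Deriving non-uniqueness from an instability at $t=0$ follows [JS, ABC]. Passing a perturbation through separated scales is the strategy of [CP, HQSZ]. Our building blocks are shear flows with divergence-free stress, like the Mikado flows of [DS]. The proof of Theorem 2 uses a norm of negative vertical order, as does [LLTW].

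## 2. Linear estimates

Fix $0<\epsilon\le1/100$ and put $\alpha=-\frac12+3\epsilon$. Time ranges over a short interval $(0,T)$, and **$r$ always denotes $\sqrt t$**. Implied constants never depend on $T$. We write $\langle y\rangle=1+|y|$ and $f\odot g=f\otimes g+g\otimes f$.

Let $\|f\|=\operatorname{ess\,sup}_z\|f(\cdot,z)\|_{L^3(\mathbb T^2)}$. We write
$$f=O_3(r^\sigma)\ \text{ if }\ \|f(t)\|\lesssim r^{\sigma+2/3},\qquad f=O_\infty(r^\sigma)\ \text{ if }\ \|f(t)\|_{L^\infty}\lesssim r^{\sigma},$$
and $f=O_*(r^\sigma)$ if both hold. Exponents add in a product of an $O_3$ term and an $O_\infty$ term.

Our unknown will be the forcing term of a linear problem. It lies in the Banach space $X$ with norm $\|F\|_X=[F]_0+[F]_I$, where
$$[F]_0=\operatorname*{ess\,sup}_{0<t<T}r^{4/3-\alpha}\|F(t)\|,\qquad [F]_I=\operatorname*{ess\,sup}_{0<t<T}r^{4/3-\epsilon}\|IF(t)\| .$$
Thus $F\in X$ means $F=O_3(r^{\alpha-2})$ and $IF=O_3(r^{\epsilon-2})$. Call $F$ *negligible* if
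$$F=O_3(r^{\alpha-2+\epsilon})\quad\text{and}\quad IF=O_3(r^{2\epsilon-2}). \tag{2.1}$$
In that case $\|F\|_X\lesssim T^{\epsilon/2}$. Every $F=O_3(r^{-7/4})$ is negligible.

Let $S(\tau)$ be the heat semigroup on $(0,1)$ with the given boundary conditions, and set
$$D_0F=\int_0^te^{(t-s)\Delta_x}F(s)\,ds,\qquad DF=\int_0^te^{(t-s)\Delta_x}S(t-s)F(s)\,ds .$$
Let $\mathcal DF$ be the solution $V$, with values in $H$, of
$$\partial_tV-\Delta V+\nabla p=F,\qquad \partial_zp=0,\qquad V(0)=0,$$
with the given boundary conditions. It is well defined because $X\subset L^1(0,T;L^2)$. Finally put
$$\Pi F=\mathcal DF-DF,\qquad W_F=w[D_0F].$$

**Lemma 4.** *Let $k\in\{0,1\}$. If $\sigma>-2/3$, then*
$$F=O_3(r^{\sigma-2})\quad\Longrightarrow\quad\nabla^kD_0F,\ \nabla_{x,z}^kDF=O_*(r^{\sigma-k}). \tag{2.2}$$
*If $[F]_I\le1$, then*
$$w[DF],\ W_F,\ z^{-1}w[\Pi F]=O_*(r^{\epsilon-1}),\qquad \nabla_{x,z}^k\Pi F=O_*(r^{\epsilon-k}). \tag{2.3}$$
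*If $[F]_0\le1$, then*
$$\partial_zW_F=O_3(r^{\alpha-1}),\qquad w[DF]-W_F=O_3(r^\alpha). \tag{2.4}$$

*Proof.* By repeated reflection, $S(\tau)f$ is the convolution of a 4-periodic extension of $f$ with a Gaussian. Hence
$$\|\partial_z^kS(\tau)f\|\lesssim\tau^{-k/2}\|f\|,\qquad \|(S(\tau)-1)f\|\lesssim\tau^{1/2}\|\partial_zf\|\ \text{ if } f|_{z=0,1}=0. \tag{2.5}$$
By symmetry, $IS(\tau)f(z)=\int_0^1f\psi$ with $\psi=S(\tau)1_{(0,z)}$. The extended indicator has bounded variation on each period. So $\|\psi\|_{L^\infty}+\|\psi'\|_{L^1}\lesssim1$ and $\|\psi-1_{(0,z)}\|_{L^1}\lesssim\tau^{1/2}$. Integrating by parts for the first bound below, we get
$$\|IS(\tau)f\|\lesssim\|If\|,\qquad \|I(S(\tau)-1)f\|\lesssim\tau^{1/2}\|f\|. \tag{2.6}$$

Let $\mathbb Q=\nabla\Delta_x^{-1}\operatorname{div}$, which is bounded on $L^3(\mathbb T^2)$. The constraint $V\in H$ says exactly that $\mathbb QV$ has zero vertical mean. Therefore
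$$\Pi F=\int_0^te^{(t-s)\Delta_x}\,\mathbb Q\,(S_*-S)(t-s)F(s)\,ds .$$
Here $S_*(\tau)$ is the projection onto mean-zero functions on $(0,1)$, followed by the heat semigroup under the mean-zero constraint.

At the point $\mu^2$, the difference of the resolvents of $S_*$ and $S$ maps $f$ to
$$-\mu^{-2}\,\varphi_\mu\,\frac{\int_0^1f\varphi_\mu}{\int_0^1\varphi_\mu},$$
where $\mu^2\varphi_\mu-\varphi_\mu''=\mu^2$ with the given boundary conditions. Explicitly, $\varphi_\mu$ is $1$, or $1-\cosh(\mu z)/\cosh\mu$, or its mirror image, or $1-\cosh(\mu(z-\frac12))/\cosh(\mu/2)$. For $|\arg\mu|\le3\pi/8$ and large $|\mu|$,
$$\|\varphi_\mu\|_{L^\infty}+\|\varphi_\mu'\|_{L^1}+|\mu|^{-1}\|\varphi_\mu'\|_{L^\infty}\lesssim1,\qquad \Big|\int_0^1\varphi_\mu\Big|\ge\tfrac12 .$$
Integration by parts gives $\|\int_0^1 f\varphi_\mu\|\lesssim\|If\|$. Invert the Laplace transform along the boundary of $\{|\arg\mu^2|<3\pi/4,\ |\mu^2|>1/\tau\}$. For small $\tau$ this gives
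$$\|\partial_z^k(S_*-S)(\tau)f\|\lesssim\tau^{-k/2}\|If\|. \tag{2.7}$$

The operator $\nabla^ke^{\tau\Delta_x}$ has norm $\lesssim\tau^{-k/2}$ on $L^3$, and norm $\lesssim\tau^{-k/2-1/3}$ from $L^3$ to $L^\infty$. Also $\partial_zW_F=-\operatorname{div}D_0F$, and $z^{-1}w[\Pi F]$ is a vertical average of $-\operatorname{div}\Pi F$. All the claims now follow from (2.5)–(2.7) and
$$\int_0^t(t-s)^{-\beta}s^{\sigma/2-2/3}\,ds\lesssim t^{\sigma/2+1/3-\beta}\qquad(\beta<1,\ \sigma>-2/3).\qquad\square$$

## 3. An unstable model operator

In this section, implied constants are independent of the parameters $\lambda$, $j$ and $J$ introduced below.

### 3.1 Profiles

A *jet* is a field $e^\perp g(x\cdot e,t)$ on $\mathbb R^2\times[0,\infty)$. Here $|e|=1$, and $g$ is a real solution of the one-dimensional heat equation with $\hat g(\cdot,0)\in C_c^\infty(\{|k|>2\})$.

A jet $f$ solves $\partial_tf=\Delta_xf$ and satisfies $\operatorname{div}(f\otimes f)=0$. It is $O(e^{-t}\langle x\cdot e\rangle^{-2})$, as is each of its derivatives. Let $G$ be the two-dimensional heat kernel, and put $d=d(x,t)=|x|+\sqrt t$.

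**Lemma 5.** *There are a jet $a$ and a field $b$ on $\mathbb R^2\times[0,\infty)$ with the following properties.*

*(i) $|a|\lesssim d^2e^{-t}$, $\ |\nabla a|\lesssim d\,e^{-t}$, and $|b|+|\nabla b|\lesssim\langle d\rangle^{-20}$.*

*(ii) The $2\times2$ matrix $\Gamma$ defined by*
$$\Gamma m=-\int_0^\infty\!\!\int_{\mathbb R^2}b\ \operatorname{div}D_0\operatorname{div}(a\odot mG)\,dx\,dt \tag{3.1}$$
*is invertible, with operator norm $|\Gamma^{-1}|\le\frac12$.*

*(iii) For each $\eta>0$ there is a finite sum of jets $\tilde b$ with $|\nabla^k(b-\tilde b)|\le\eta e^{-t}$ for $k=0,1$.*

*Proof.* Choose a nonzero even function $\hat f_0\in C_c^\infty(\{2<|k|<4\})$ with integral zero, nonnegative for $|k|\le3$ and nonpositive for $|k|\ge3$. Let $f$ be the heat flow of $f_0$, and let $a=(f(x_2,t),0)$. Since $f$ is even in $x_2$ and $f(0,0)=0$, the bounds on $a$ hold.

For $\xi\ne0$, direct integration gives
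$$\Xi(\xi):=\int_0^\infty e^{-t|\xi|^2}\widehat{D_0(fG)}(\xi,t)\,dt=\frac1{4\pi|\xi|^2}\int_{\mathbb R}\frac{\hat f_0(k)\,dk}{|\xi|^2+k^2+|\xi-ke_2|^2}.$$
This function is real, even and smooth. It is positive at $\xi=(3,0)$, because
$$\int\hat f_0(k)\Big[\frac1{18+2k^2}-\frac1{36}\Big]dk>0 .$$
Take a radial $\varrho\ge0$ in $C_c^\infty(\{2<|\xi|<4\})$ that is positive on $|\xi|=3$. Define the real field $b$ by
$$\hat b(\xi,t)=e^{-t|\xi|^2}\varrho(\xi)\,\xi_1\,\Xi(\xi)\,\xi^\perp .$$
It satisfies (i). Since $\operatorname{div}\operatorname{div}(a\odot mG)=2\partial_1(m\cdot\nabla)(fG)$, Plancherel's theorem gives
$$m^\perp\cdot\Gamma m=\frac1{2\pi^2}\int\varrho\,\xi_1^2\,\Xi^2\,(m\cdot\xi)^2\,d\xi>0\qquad(m\ne0).$$
Multiplying $\varrho$ by a large constant gives (ii).

Polar coordinates in $\xi$ give $b=\int_0^\pi b_\theta\,d\theta$, where the jets $b_\theta=e_\theta^\perp g_\theta(x\cdot e_\theta,t)$ depend smoothly on $\theta$. For $k=0,1$,
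$$|\partial_\theta\nabla^kb_\theta|\lesssim e^{-t}\big(1+|\partial_\theta(x\cdot e_\theta)|\,\langle x\cdot e_\theta\rangle^{-2}\big).$$
The function $\theta\mapsto x\cdot e_\theta$ has at most two intervals of monotonicity on $(0,\pi)$. So the integral of the right side over $\theta$ is $\lesssim e^{-t}$, uniformly in $x$. A Riemann sum with $K$ equal steps therefore has error $\lesssim e^{-t}/K$, which proves (iii). $\square$

### 3.2 Scales and the model

Let $\lambda$ be large, with $\lambda^{2\epsilon}\ge2$. Put $r_j=\lambda^{-j}$ for $j\ge J$, and $T=r_J^2$. The integer $J$ is chosen last. Define
$$A=r^{-1/2-4\epsilon},\qquad h=r^{2\epsilon},\qquad n=r^{-1+6\epsilon},\qquad L=r^{1-12\epsilon},$$
and let $A_j,h_j,n_j,L_j$ be their values at $r=r_j$. These are the amplitude, height, vertical frequency and horizontal extent of the flow in the $j$-th slab. They satisfy
$$A^2hn=r^{-2},\qquad r^{\epsilon-1}An=r^{\alpha-2},\qquad hA\,r^{\alpha-1}=r^{\epsilon-2}. \tag{3.2}$$

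Fix $\chi\in C_c^\infty(\frac12,1)$ with $\int\chi^2=1$. Put $\chi_j=\chi(z/h_j)$ and $\omega_j=\chi_j^2/h_j$, so that $\int\omega_j=1$. The slabs $h_j/2<z<h_j$ are disjoint, and slab $j+1$ lies below slab $j$.

Fix a smooth cutoff $\phi$ supported in the unit disc and equal to $1$ near $0$. For a field $f$ on $\mathbb R^2\times[0,\infty)$, define a field on the torus by
$$f^{(j)}(x,t)=\phi(x/L_j)\,f(x/r_j,t/r_j^2).$$

Let $B(x,t)=\lambda^{3+\epsilon}b(\lambda x,\lambda^2t)$. By Lemma 5(iii) there are jets $B_1,\dots,B_K$, depending on $\lambda$, whose sum $\tilde B$ satisfies
$$|\nabla^k(B-\tilde B)|\le\lambda^{-1}e^{-t}\qquad(k=0,1). \tag{3.3}$$
For a scalar function $W$ and for $F\in X$, define
$$\mathcal K_jW=r_j^{-2}\operatorname{div}\Big(a^{(j)}\odot D_0(\tilde B^{(j)}W)-\tilde B^{(j)}\odot D_0(a^{(j)}W)\Big),$$
$$\mathcal MF=\sum_{j\ge J}\omega_j\,\mathcal K_jW_F .$$
The operator $\mathcal K_j$ acts at each height $z$ separately.

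To estimate such sums we use the norms
$$|\Phi|_j=\operatorname*{ess\,sup}_{0<t<T}\ r^{4/3-\epsilon}\max(r/r_j,\,r_j/r)^{1/4}\,\|\Phi(t)\| .$$
The numbers $\min(r/r_j,r_j/r)^{1/4}$ have bounded sum over $j$, and $\omega_j\min(r/r_j,r_j/r)^{1/4}\lesssim r^{-2\epsilon}$. Hence
$$\Big[\sum_j\omega_j\Phi_j\Big]_I\lesssim\sup_j|\Phi_j|_j,\qquad \Big[\sum_j\omega_j\Phi_j\Big]_0\lesssim r_J^{1/4}\sup_j|\Phi_j|_j . \tag{3.4}$$

### 3.3 Approximation by an operator of rank two

With $G$ now the heat kernel of the torus, and $m\in\mathbb R^2$, set
$$\ell_jW=r_j^{-3-\epsilon}\int_0^T\!\!\int_{\mathbb T^2}B^{(j)}W\,dx\,dt,\qquad E_jm=r_j^{1+\epsilon}\operatorname{div}(a^{(j)}\odot mG).$$

**Lemma 6.** *Suppose $W=W(x,t)$ satisfies $|W|\le r^{\epsilon-1}$ and $\|W(t)\|\le r^{\epsilon-1/3}$. Then*
$$|\ell_jW|\lesssim1,\qquad |E_jm|_j\lesssim|m|,\qquad |\mathcal K_jW-E_j\ell_jW|_j\lesssim\lambda^{-1/2}.$$

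*Proof.* Rescale $x$ by $r_j$, $t$ by $r_j^2$, $W$ by $r_j^{\epsilon-1}$, and the outputs of $\mathcal K_j$ and $E_j$ by $r_j^{\epsilon-2}$. This reduces us to $r_j=1$, on a large torus, with $t$ at most a constant times the square of the period. Let $|x|$ denote the distance to $0$. Then, uniformly,
$$|\nabla^kG|\lesssim r^{-2-k}e^{-|x|^2/8t}\lesssim r^{1-k}d^{-3}.$$
For $0<\tau\le t$ and fixed $\beta\in\mathbb R$, it follows that
$$|\nabla^kG(\cdot,\tau)|*(|\cdot|+r)^\beta\lesssim\tau^{-k/2}d^{\beta}. \tag{3.5}$$
We keep the names $a,B,\tilde B$ for the cut-off fields. The bounds on $a$ and (3.3) persist up to constants, and
$$|\nabla^kB|\lesssim\lambda^{3+\epsilon+k}\langle\lambda d\rangle^{-20}\qquad(k=0,1).$$
In particular,
$$|E_jm|\lesssim e^{-t}d^{-1}|m|. \tag{3.6}$$
Since $\|d^{-1}\|\lesssim r^{-1/3}$, this proves the second claim.

*Step 1: replacing $\tilde B$ by $B$.* For $|f|\le1$ we have $\|\nabla^kD_0(fW)\|\lesssim r^{\epsilon+5/3-k}$. By (3.3), the replacement changes $\mathcal K_jW$ by at most $C\lambda^{-1}e^{-t}(1+r)r^{\epsilon+2/3}$ in $L^3$. This is $O(\lambda^{-1})$ in $|\cdot|_j$.

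*Step 2: the second term of $\mathcal K_j$.* By (3.5), $|\nabla^kD_0(aW)|\lesssim d^2r^{1+\epsilon-k}$. Hence
$$|\operatorname{div}(B\odot D_0(aW))|\lesssim\lambda^{1+\epsilon}r^\epsilon\langle\lambda d\rangle^{-17}.$$
Its $L^3$ norm is $\lesssim\lambda^{1/3+\epsilon}r^\epsilon\langle\lambda r\rangle^{-10}$. So its $|\cdot|_j$ norm is $\lesssim\lambda^{-3/4+\epsilon}$.

*Step 3: the first term.* Let $g=BW$ and $m=\iint g=\ell_jW$. The bounds on $B$ and $W$ give
$$\iint|g|\,\langle\lambda d\rangle\,dx\,dt\lesssim1,\qquad |g|\lesssim r^{-1}d^{-3}\langle\lambda d\rangle^{-1}. \tag{3.7}$$
In particular $|m|\lesssim1$. We claim that
$$|\nabla^k(D_0g-mG)|\lesssim r^{1-k}d^{-3}\langle\lambda r\rangle^{-1}\qquad(k=0,1). \tag{3.8}$$
Fix $(x,t)$ and split the integrals defining $D_0g$ and $m$ according to whether $d(y,s)\le r/2$.

Where $d(y,s)\le r/2$, the mean value theorem gives
$$|\nabla^kG(x-y,t-s)-\nabla^kG(x,t)|\lesssim\frac{d(y,s)}r\ r^{1-k}d(x,t)^{-3}.$$
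By (3.7), $\iint|g|\min(1,d(y,s)/r)\,dy\,ds\lesssim\langle\lambda r\rangle^{-1}$. This controls the near region, and also the contribution of the far region to $m\nabla^kG$.

In the far region, (3.7) gives $|g(y,s)|\lesssim s^{-1/2}(|y|+r)^{-3}\langle\lambda r\rangle^{-1}$. Its contribution to $\nabla^kD_0g$ is then controlled by (3.5). This proves (3.8).

By Lemma 5(i) and (3.8),
$$|\operatorname{div}(a\odot(D_0g-mG))|\lesssim e^{-t}d^{-1}\langle\lambda r\rangle^{-1}.$$
Its $|\cdot|_j$ norm is at most a constant times
$$\sup_r\ r^{1-\epsilon}\max(r,1/r)^{1/4}e^{-r^2}(\lambda r)^{-1/2}\lesssim\lambda^{-1/2}.\qquad\square$$

### 3.4 The kernel of $1-\mathcal M$

Call a bounded operator on a Banach space *$C$-split* if it has a two-dimensional kernel and a right inverse of norm at most $C$. We use two elementary facts.

**(a)** If $\mathcal T$ is $C$-split and $\|\mathcal T'-\mathcal T\|\le1/(2C)$, then $\mathcal T'$ is $2C$-split. Indeed, if $\mathcal R$ is the right inverse, then $\mathcal T'=\mathcal T(1+\mathcal R(\mathcal T'-\mathcal T))$, and the second factor is invertible.

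**(b)** If $1-\Lambda\mathcal E$ is $C$-split with right inverse $\mathcal R$, then $1-\mathcal E\Lambda$ is $(1+C\|\mathcal E\|\|\Lambda\|)$-split. Indeed, $1+\mathcal E\mathcal R\Lambda$ is a right inverse, and $\mathcal E$ and $\Lambda$ are mutually inverse maps between the two kernels.

**Proposition 7.** *There are $\lambda$ and $C$ such that $1-\mathcal M$ is $C$-split on $X$ for all large $J$. Moreover $[\mathcal MF]_0\lesssim r_J^{1/4}\|F\|_X$.*

*Proof.* Let $Y$ be the space of bounded sequences $m=(m_j)_{j\ge J}$ with $m_j\in L^\infty((h_j/2,h_j);\mathbb R^2)$. Define $\Lambda:X\to Y$ and $\mathcal E:Y\to X$ by
$$(\Lambda F)_j(z)=\ell_j\big(W_F(\cdot,z,\cdot)\big),\qquad \mathcal Em=\sum_j\omega_j(z)\,E_jm_j(z).$$
By (2.3), (3.4) and Lemma 6, the bound on $[\mathcal MF]_0$ holds, and the operator norms satisfy
$$\|\Lambda\|+\|\mathcal E\|\lesssim1,\qquad\|\mathcal M-\mathcal E\Lambda\|\lesssim\lambda^{-1/2}. \tag{3.9}$$
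Because the slabs are ordered,
$$(\Lambda\mathcal Em)_j(z)=\sum_{k\ge j}\Gamma_{jk}\int_0^z\omega_km_k,\qquad \Gamma_{jk}c=-\ell_j(\operatorname{div}D_0E_kc).$$

For either sign, Lemma 6 and (2.2) give $|\operatorname{div}D_0E_kc|\lesssim r^{\epsilon-1}(r/r_k)^{\pm1/4}|c|$. Also
$$\ell_jW=r_{j+1}^{-3-\epsilon}\iint\phi(x/L_j)\,b(x/r_{j+1},t/r_{j+1}^2)\,W\,dx\,dt .$$
Therefore $|\Gamma_{jk}|\lesssim\lambda^{-|k-j-1|/4}$.

After rescaling by $r_{j+1}$, the matrix $\Gamma_{j,j+1}$ is the integral (3.1) with three changes:

- $a$ and $b$ are cut off at radii that tend to infinity with $j$;
- $\mathbb R^2$ is replaced by a torus whose period tends to infinity with $j$;
- time is truncated at $T/r_{j+1}^2\ge\lambda^2$.

By (3.6), both integrands are $\lesssim|b|$, so times $t>\lambda^2$ contribute $O(1/\lambda)$. On $t<\lambda^2$ we apply dominated convergence, first to the Duhamel integral using (3.6) and the Gaussian bounds, and then to the outer integral. Thus $|\Gamma_{j,j+1}-\Gamma|\lesssim1/\lambda$ for all $j\ge J$, once $J$ is large depending on $\lambda$.

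Write $\bar m_j=\int\omega_jm_j$ and $(\Sigma m)_j=\Gamma\bar m_{j+1}$. We have shown that
$$\|\Lambda\mathcal E-\Sigma\|\lesssim\lambda^{-1/4}. \tag{3.10}$$

The operator $1-\Sigma$ is $3$-split. Its kernel consists of the sequences $m_j=\Gamma^{J-j}c$ with $c\in\mathbb R^2$. Given $y\in Y$, put
$$c_J=0,\qquad c_{j+1}=\Gamma^{-1}(c_j-\bar y_j),\qquad m_j=y_j-\bar y_j+c_j .$$
Then $(1-\Sigma)m=y$. Since $|\Gamma^{-1}|\le\frac12$, we have $|c_j|\le\|y\|_Y$ and $\|m\|_Y\le3\|y\|_Y$.

The constants in (3.9) and (3.10) do not depend on $\lambda$. For large $\lambda$, facts (a), (b) and (a) again give the result. $\square$

## 4. The background flow

Fix $\lambda$ and the jets $B_i$ as in Proposition 7. From now on constants may depend on them and on $u_0$, but not on $j$ or $J$. The symbol $o(1)$ refers to $J\to\infty$.

### 4.1 Definition

Let
$$P(x,\vartheta,t)=\sum_{i=1}^K\sqrt{2/i}\ \big(a\cos i\vartheta+B_i\sin i\vartheta\big),$$
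and let $P_\sharp$ be its mean-zero antiderivative in $\vartheta$. An overline denotes the mean over $\vartheta$. By orthogonality,
$$\operatorname{div}\overline{P\otimes P}=0,\qquad \operatorname{div}\overline{P^{(j)}\odot D_0(W\partial_\vartheta P^{(j)})}=r_j^2\,\mathcal K_jW \tag{4.1}$$
for $W$ independent of $\vartheta$. Define
$$U_j=\partial_z\Big[\frac{A_j}{n_j}\,\chi_j(z)\,P_\sharp^{(j)}(x,n_jz,t)\Big],\qquad U=\sum_{j\ge J}U_j,\qquad v_*=u_0+U .$$
**The datum in Theorem 1 is $v_0=v_*(0)$.**

Both $U_j$ and $w[U_j]$ are supported in slab $j$, and $U_j$ has zero vertical mean. The main part of $U_j$ is $A_j\chi_jP^{(j)}$. Each derivative that falls on $\chi_j$ instead of the phase gains a factor $(n_jh_j)^{-1}=r_j^{1-8\epsilon}$.

Let $\zeta_j(x)=1_{|x|\le L_j}\sum_e\langle x\cdot e/r_j\rangle^{-2}$, where the sum runs over the directions of the finitely many jets. For $k\ge0$ and $l\ge-1$, with $\partial_z^{-1}=I$,
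$$|\nabla^k\partial_z^lU_j|\lesssim A_jr_j^{-k}n_j^l\,e^{-t/r_j^2}\zeta_j,\qquad \|\zeta_j\|_{L^q}^q\lesssim r_jL_j\quad(1\le q<\infty). \tag{4.2}$$
For $\sigma<0$ we have
$$\sum_jr_j^\sigma e^{-t/(2r_j^2)}\lesssim r^\sigma. \tag{4.3}$$
So for $t>0$ the field $U$ is smooth on $\overline\Omega$ and vanishes to infinite order on the walls. For $k,l\ge0$,
$$\nabla^k\partial_z^lU=O_\infty(Ar^{-k}n^l),\qquad w[U]=O_\infty(r^{-1/2-10\epsilon}),\qquad z\partial_zU=O_\infty(hAn). \tag{4.4}$$
Also $\int_0^1\|\nabla^kU\|_{L^\infty_x}dz\lesssim hAr^{-k}$. Consequently, if $\nabla^kV=O_3(r^{\sigma-k})$ for $k=0,1$, then
$$\operatorname{div}(U\odot V)=O_3(Ar^{\sigma-1}),\qquad I\operatorname{div}(U\odot V)=O_3(hAr^{\sigma-1}). \tag{4.5}$$

We will also use the identities
$$N(f,g)=\operatorname{div}(f\otimes g)+\partial_z(w[f]g),\qquad IN(f,g)=\operatorname{div}I(f\otimes g)+w[f]g . \tag{4.6}$$

The field $v=v_*+\mathcal DF$ solves (PE) provided
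$$F=\mathcal LF+\mathcal Q(F,F)-R, \tag{4.7}$$
where
$$R=(\partial_t-\Delta)v_*+N(v_*,v_*),$$
$$\mathcal LF=-N(v_*,\mathcal DF)-N(\mathcal DF,v_*),\qquad \mathcal Q(F,F')=-N(\mathcal DF,\mathcal DF').$$

### 4.2 The residual and the quadratic term

**Lemma 8.** *We have $\|R\|_X=o(1)$ and $\|\mathcal Q(F,F')\|_X\le o(1)\|F\|_X\|F'\|_X$.*

*Proof.* The terms of $R$ that involve only $u_0$ are bounded, hence negligible. Since the slabs are disjoint, the rest is $\sum_jR_j$, where
$$R_j=(\partial_t-\Delta)U_j+N(U_j,U_j)+N(u_0,U_j)+N(U_j,u_0).$$
The following pointwise bounds hold, each with the additional factor $Ce^{-t/r_j^2}\zeta_j$.

| Term | Bound for the term | Bound for its primitive |
|---|---|---|
| $(\partial_t-\Delta)U_j$ | $A_j/(r_jL_j)+A_jn_j^2\simeq r_j^{-5/2+8\epsilon}$ | $r_j^{-3/2+2\epsilon}$ |
| $N(u_0,U_j)+N(U_j,u_0)$ | $A_j/r_j=r_j^{-3/2-4\epsilon}$ | $r_j^{-3/2-4\epsilon}$ |
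| $N(U_j,U_j)$ | $A_j^2/r_j=r_j^{-2-8\epsilon}$ | $A_j^2/(n_jr_j)+A_j^2h_j/L_j\simeq r_j^{-2+6\epsilon}$ |

The first row holds because jets solve the horizontal heat equation, so only $\partial_z^2$ and derivatives of $\phi$ contribute.

The last entry is the only one that does not then follow from (4.2). For it, use (4.6). The following three contributions are each $O(A_j^2/(n_jr_j))$: the term $w[U_j]U_j$, the terms containing $\chi_j'$, and, after one integration by parts in $z$, the nonzero $\vartheta$-modes of $P\otimes P$. What remains is
$$A_j^2\,I(\chi_j^2)\operatorname{div}\overline{P^{(j)}\otimes P^{(j)}}.$$
By (4.1) only the derivative of $\phi$ survives here, which gives $A_j^2h_j/L_j$.

Since $\|\zeta_j\|_{L^3}\lesssim r_j^{2/3-4\epsilon}$, summation by (4.3) gives
$$\sum_jR_j=O_3(r^{-5/2+4\epsilon}),\qquad I\sum_jR_j=O_3(r^{-2+2\epsilon}).$$
This is (2.1).

Now let $\|F\|_X,\|F'\|_X\le1$. By Lemma 4,
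$$\nabla_{x,z}^k\mathcal DF=O_*(r^{\alpha-k})\quad(k=0,1),\qquad w[\mathcal DF]=O_*(r^{\epsilon-1}), \tag{4.8}$$
and likewise for $F'$. Hence $\mathcal Q(F,F')=O_3(r^{\alpha-2+\epsilon})$. By (4.6), $I\mathcal Q(F,F')=O_3(r^{2\alpha-1})=O_3(r^{6\epsilon-2})$. So $\mathcal Q(F,F')$ is negligible. $\square$

### 4.3 The linearised operator

**Proposition 9.** *There is a constant $C$ such that $1-\mathcal L$ is $C$-split on $X$ for all large $J$.*

*Proof.* Define
$$\mathcal L_1F=-\partial_z(w[DF]\,U),\qquad \mathcal L_2F=-\operatorname{div}(U\odot DF).$$

*Step 1: $\mathcal L=\mathcal L_1+\mathcal L_2+o(1)$ in operator norm.* Let $\|F\|_X\le1$ and $V=\mathcal DF$. By (4.6), the difference $(\mathcal L_1+\mathcal L_2-\mathcal L)F$ is the sum of the four terms below. Each is negligible by (2.3), (4.4) and (4.8).

- $N(u_0,V)+N(V,u_0)=O_3(r^{\alpha-1})$.
- $\operatorname{div}(U\odot\Pi F)=O_3(Ar^{\epsilon-1})$.
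- $\partial_z(w[U]V)=O_3(r^{\alpha-3/2-10\epsilon})$, with primitive $O_3(r^{-1-7\epsilon})$.
- $\partial_z(w[\Pi F]U)=(z^{-1}w[\Pi F])\,z\partial_zU-(\operatorname{div}\Pi F)U=O_3(hr^{\alpha-2})$, with primitive $O_3(Ar^{\epsilon-1})$.

*Step 2: $\mathcal L_1$ and $\mathcal L_2$ are uniformly bounded, and their squares are $o(1)$.* We have
$$\mathcal L_1F=-w[DF]\,\partial_zU+(\operatorname{div}DF)\,U,\qquad I\mathcal L_1F=-w[DF]\,U .$$
Note that $rA=r^{1/2-4\epsilon}=o(1)$. Lemma 4, (3.2), (4.4) and (4.5) give
$$[\mathcal L_1F]_0\lesssim[F]_I+o(1)[F]_0,\qquad[\mathcal L_1F]_I\le o(1)[F]_I,$$
$$[\mathcal L_2F]_0\le o(1)[F]_0,\qquad[\mathcal L_2F]_I\lesssim[F]_0 .$$
Both claims follow.

*Step 3: $\mathcal L_2\mathcal L_1=\mathcal M+o(1)$.* Let $\|F\|_X\le1$. Both $[\mathcal L_2\mathcal L_1F]_0$ and $[\mathcal MF]_0$ are $o(1)$, so we only need to compare primitives.

Put $W=W_F$ and $g=W\partial_zU$. By (2.2)–(2.4) and (4.4),
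$$\mathcal L_1F+g=O_3(r^{\alpha-2+\epsilon}),\qquad g=O_3(r^{\alpha-2}),\qquad\partial_zg=O_3(r^{\alpha-2}n).$$
The field $g$ vanishes on the walls. Interpolating the two bounds in (2.5) gives
$$\|(S(\tau)-1)g\|\lesssim\tau^{1/12}\|g\|^{5/6}\|\partial_zg\|^{1/6}.$$
Thus $\tau^{-1/12}(S(\tau)-1)g=O_3(r^{\sigma-2})$ with $\sigma=\alpha-\frac16+\epsilon>-\frac23$, and the Duhamel integral converges. Together with (2.2), this gives
$$\nabla^k(D\mathcal L_1F+D_0g)=O_3(r^{\alpha+\epsilon-k})\qquad(k=0,1).$$
By (4.5) and (3.2),
$$I\mathcal L_2\mathcal L_1F=\sum_jI\operatorname{div}\big(U_j\odot D_0(W\partial_zU_j)\big)+O_3(r^{2\epsilon-2}). \tag{4.9}$$
There are no cross terms between slabs, because $D_0$ is local in $z$.

The $j$-th integrand in (4.9) is a fixed finite linear combination of terms
$$A_j^2n_j\,(n_jh_j)^{-l}\,\psi(z/h_j)\,e^{\mathrm ikn_jz}\,\Theta,\qquad \Theta=\operatorname{div}\big(f_1^{(j)}\odot D_0(f_2^{(j)}W)\big).$$
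Here $l\ge0$ and $k$ are integers, $\psi\in C_c^\infty(\frac12,1)$, and $f_1,f_2\in\{a,B_1,\dots,B_K\}$. By (4.1) and $A_j^2h_jn_jr_j^2=1$, the terms with $l=k=0$ add up to exactly $\omega_j\mathcal K_jW$.

By (2.2)–(2.4),
$$\|\Theta\|+\|\partial_z\Theta\|\lesssim e^{-t/(2r_j^2)}\,r^{\alpha+2/3}.$$
The primitive of every other term has norm $\lesssim A_j^2(\|\Theta\|+\|\partial_z\Theta\|)$. For $l\ge1$ this holds because the slab has height at most $h_j$. For $k\ne0$ it follows by integrating by parts in $z$. By (4.3), these terms sum to $O_3(A^2r^\alpha)=O_3(r^{-3/2-5\epsilon})$. This completes Step 3.

*Step 4: factorisation.* By Steps 1–3,
$$(1-\mathcal L_2)(1-\mathcal M)(1-\mathcal L_1)=1-\mathcal L_1-\mathcal L_2+o(1)=1-\mathcal L+o(1).$$
The outer factors have the uniformly bounded inverses $(1+\mathcal L_i)(1-\mathcal L_i^2)^{-1}$. Proposition 7 and fact (a) finish the proof. $\square$

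## 5. Proofs of Theorem 1 and Corollary 3

*Proof of Theorem 1.* Choose $\epsilon\le1/100$ so small that
$$\tfrac14+2\epsilon\le\gamma,\qquad \nu:=2-10\epsilon-q(\tfrac12+10\epsilon)>0 .$$
Let $\mathcal R$ be the right inverse of $1-\mathcal L$ from Proposition 9. Let $F_0$ range over the unit ball of the two-dimensional space $\ker(1-\mathcal L)$. By Lemma 8, for large $J$ the map
$$F\mapsto F_0+\mathcal R\big(\mathcal Q(F,F)-R\big)$$
is a contraction of the ball of radius $2$ in $X$. Its fixed point solves (4.7). Put $v=v_*+\mathcal DF$.

*The datum.* By (4.2),
$$\|U_j(t)\|_{L^q}^q+\|w[U_j(t)]\|_{L^q}^q\lesssim\Big(\frac{A_j}{n_jr_j}\Big)^qh_jr_jL_j=r_j^\nu,$$
$$\int_0^\infty\|\nabla_{x,z}U_j\|_{L^2}^2\,dt\lesssim A_j^2h_jr_jL_j=r_j^{1-18\epsilon}.$$
So $v_*\in C([0,T];H)\cap L^2(0,T;H^1_\sigma)$, and $v_0$ is as close to $u_0$ as required when $J$ is large. The supports of the $U_j$ accumulate only at $(x,z)=(0,0)$, so $v_0$ is smooth elsewhere.

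*Property 1.* We have $F\in L^1(0,T;L^2)\cap L^\infty_{loc}((0,T];L^2)$. By the linear $L^2$ theory, $\mathcal DF$ lies in $C([0,T];H)\cap L^2(0,T;H^1_\sigma)$, vanishes at $t=0$, and is strong on every $[\tau,T]$ with $\tau>0$.

Hence $v$ is a strong solution of (PE) on $[\tau,T]$ and satisfies the energy equality there. Letting $\tau\to0$ gives the energy equality and the weak formulation from time $0$, with $v(0)=v_0$. We continue $v$ beyond $T$ by the global strong solution with datum $v(T)\in H^1_\sigma$.

*Property 2.* By (4.4) and (4.8), on $(0,T)$ we have
$$\|v(t)\|_{L^\infty}\lesssim t^{-1/4-2\epsilon},\qquad \|w[v(t)]\|_{L^\infty}\lesssim t^{-1/2+\epsilon/2}.$$

*Property 3.* The right side of (4.7) depends only on $\mathcal DF=v-v_*$. So $v|_{(0,T)}$ determines $F$, and $F$ determines $F_0$. Different choices of $F_0$ therefore give different solutions on $(0,T)$. If two of them agreed on some $(0,\tau)$, they would agree on $(0,T)$ by uniqueness of strong solutions. $\square$

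**Remark.** Theorem 1 also holds with a Coriolis term $fv^\perp$, since it adds only negligible terms to $R$ and $\mathcal L$.

*Proof of Corollary 3.* We use [FGK, Theorem 1.1] with both exponents equal to $2$. It gives the following for $v_1\in H^2\cap H^1_\sigma$ and small $\delta$. The system (NS$_\delta$) has a strong solution on $(0,1)$ with datum $(v_1,w[v_1])$. Its horizontal part differs from the strong solution of (PE) by $O(\delta)$ in $H^1_tL^2\cap L^2_tH^2$.

Choose $t_k\to0$ with $v(t_k)\in H^2\cap H^1_\sigma$, and apply this with $v_1=v(t_k)$. Take $\delta_k\le1/k$ so small that $\delta_k\|w[v(t_k)]\|_{L^2}$ and the error in $C([0,1];L^2)$ are at most $1/k$. The claim follows because $v\in C([0,\infty);H)$. $\square$

## 6. Proof of Theorem 2

In this section $\|\cdot\|$ and $(\cdot,\cdot)$ denote the norm and inner product of $L^2(\Omega)$. Let $\kappa=Ct^{-\gamma}$ be the assumed bound. We may take $\gamma\ge0$, and we work at times so small that $1\le\kappa\ll r^{-1/2}$.

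Put $V=u-v$ and $\mathsf d=\|\nabla_{x,z}V\|$. Then
$$\partial_tV-\Delta V+\nabla p+\operatorname{div}(u\otimes V+V\otimes v)+\partial_z\big(w[u]V+w[V]v\big)=0 .$$
Since $u$ and $v$ are bounded for positive times, $\partial_tV\in L^2_{loc}((0,T];(H^1_\sigma)')$. This justifies the tests below. The energy inequality and weak continuity give $\|V(t)\|\to0$ as $t\to0$. Testing with $V$ gives
$$\tfrac12\tfrac d{dt}\|V\|^2+\mathsf d^2\le\kappa\big(\|V\|+\|w[V]\|\big)\,\mathsf d . \tag{6.1}$$

We control $w[V]$ through a modified primitive that removes the pressure. Let
$$\psi=\min\Big(1,\frac zr,\frac{1-z}r\Big),\qquad\theta=\frac{I\psi}{\int_0^1\psi},\qquad \mathcal If=I(\psi f)-\theta\int_0^1\psi f\,dz,\qquad M=\mathcal IV .$$
We have $\operatorname{div}\int_0^1V\,dz=0$, and $\psi=1$ outside a set of length $2r$. Hence $\|w[V]+\operatorname{div}M\|\lesssim r^{1/2}\mathsf d$. Since $\kappa r^{1/2}$ is small, (6.1) yields
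$$\tfrac d{dt}\|V\|^2+\mathsf d^2\le C_1\kappa^2\big(\|V\|^2+\|\nabla M\|^2\big). \tag{6.2}$$

Next we test with
$$\varphi=\mathcal I^*M=\psi\Big(\int_z^1M-\int_0^1\theta M\Big).$$
This field vanishes on the walls, and it has zero vertical mean because $\mathcal I1=0$. So $\varphi\in H^1_\sigma$, and
$$\begin{aligned}\tfrac12\tfrac d{dt}\|M\|^2+\|\nabla M\|^2={}&((\partial_t\mathcal I)V,M)-(\partial_zV,\partial_z\varphi)+(u\otimes V+V\otimes v,\nabla\varphi)\\&+(w[V]v,\partial_z\varphi)+(w[u]V,\partial_z\varphi).\end{aligned}$$
For $k=0,1$ we have the pointwise bound
$$|\partial_z\nabla^k\varphi|\le|\nabla^kM|+2|\psi'|\,\|\nabla^kM\|_{L^2_z}.$$
We estimate the five terms in order.

1. Since $\|\partial_t\psi\|_{L^1_z}+\|\partial_t\theta\|_{L^\infty_z}\lesssim1/r$,
$$\|(\partial_t\mathcal I)V\|\lesssim r^{-1}\|V\|_{L^2_xL^\infty_z}\lesssim r^{-1/2}\mathsf d+r^{-3/2}\|V\| .$$
2. Since $\|\psi'\|_{L^2_z}\lesssim r^{-1/2}$, the second term is $\lesssim r^{-1/2}\mathsf d\,\|M\|$.
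3. The third term is $\lesssim\kappa\|V\|\|\nabla M\|$.
4. The fourth term is at most $\kappa\|w[V]\|_{L^2_xL^\infty_z}\|\partial_z\varphi\|_{L^2_xL^1_z}\lesssim\kappa\,\mathsf d\,\|M\|$.
5. Write $w[u]=-\operatorname{div}\Psi$ with $\Psi=Iu-z\int_0^1u\,dz$. Then $|\Psi|\le2\kappa\min(z,1-z)$, so $|\Psi|(1+|\psi'|)\lesssim\kappa$. Integrating by parts in $x$ bounds the fifth term by $C\kappa\big(\mathsf d\|M\|+\|V\|\|\nabla M\|\big)$.

Together these give
$$\tfrac d{dt}\|M\|^2+\|\nabla M\|^2\le C\kappa^2\|V\|^2+C\|M\|\big(r^{-1/2}\mathsf d+r^{-3/2}\|V\|\big). \tag{6.3}$$

Let $m(t)=\sup_{s\le t}\|M(s)\|$. Since $\mathsf d\in L^2_t$ and $\|V\|$ is bounded, integrating (6.3) gives $m^2\lesssim t^{1-2\gamma}+t^{1/4}m$. Hence $m\lesssim t^{1/4}$. Therefore
$$\mathsf E=\|V\|^2+C_1\kappa^2\|M\|^2$$
tends to $0$ as $t\to0$.

Because $\kappa$ is nonincreasing, (6.2), (6.3) and Young's inequality give
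$$\mathsf E'\le C\big(\kappa^4+\kappa^2r^{-1}+\kappa r^{-3/2}\big)\mathsf E\le Ct^{-\gamma-3/4}\,\mathsf E .$$
The coefficient is integrable because $\gamma<1/4$. So $V=0$ for small times. The same argument can be restarted at any time at which $V=0$, and $V$ is continuous in $L^2$. Hence $V=0$ on $[0,T]$. $\square$

## References

[ABC] D. Albritton, E. Brué, M. Colombo, *Non-uniqueness of Leray solutions of the forced Navier–Stokes equations*, Ann. of Math. 196 (2022).

[AG] P. Azérad, F. Guillén, *Mathematical justification of the hydrostatic approximation in the primitive equations of geophysical fluid dynamics*, SIAM J. Math. Anal. 33 (2001).

[BI] T. Binz, Y. Iida, *Uniqueness of weak solutions to the primitive equations in some anisotropic spaces*, arXiv:2309.03443.

[BMT] D. Boutros, S. Markfelder, E. S. Titi, *Nonuniqueness of generalised weak solutions to the primitive and Prandtl equations*, arXiv:2305.14505.

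[CP] M. Coiculescu, S. Palasek, *Non-uniqueness of smooth solutions of the Navier–Stokes equations from critical data*, arXiv:2503.14699.

[CT] C. Cao, E. S. Titi, *Global well-posedness of the three-dimensional viscous primitive equations of large scale ocean and atmosphere dynamics*, Ann. of Math. 166 (2007).

[DS] S. Daneri, L. Székelyhidi Jr., *Non-uniqueness and h-principle for Hölder-continuous weak solutions of the Euler equations*, Arch. Ration. Mech. Anal. 224 (2017).

[FGK] K. Furukawa, Y. Giga, T. Kashiwabara, *The hydrostatic approximation for the primitive equations by the scaled Navier–Stokes equations under the no-slip boundary condition*, J. Evol. Equ. 21 (2021).

[GGHHK] Y. Giga, M. Gries, M. Hieber, A. Hussein, T. Kashiwabara, *Analyticity of solutions to the primitive equations*, Math. Nachr. 293 (2020).

[HK] M. Hieber, T. Kashiwabara, *Global strong well-posedness of the three dimensional primitive equations in $L^p$-spaces*, Arch. Ration. Mech. Anal. 221 (2016).

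[HQSZ] T. Y. Hou, X. Qin, P. Song, W. Zhang, *A viscous cascade construction of nonunique Leray–Hopf solutions to the unforced 3D Navier–Stokes equations*, arXiv:2611.06117.

[HWY] T. Y. Hou, Y. Wang, C. Yang, *Nonuniqueness of Leray–Hopf solutions to the unforced incompressible 3D Navier–Stokes equation*, arXiv:2509.25116.

[JS] H. Jia, V. Šverák, *Are the incompressible 3d Navier–Stokes equations locally ill-posed in the natural energy space?*, J. Funct. Anal. 268 (2015).

[Ju] N. Ju, *On $H^2$ solutions and $z$-weak solutions of the 3D primitive equations*, arXiv:1507.06685.

[KPRZ] I. Kukavica, Y. Pei, W. Rusin, M. Ziane, *Primitive equations with continuous initial data*, Nonlinearity 27 (2014).

[KZ] I. Kukavica, M. Ziane, *On the regularity of the primitive equations of the ocean*, Nonlinearity 20 (2007).

[LLTW] J. Li, L. Liu, E. S. Titi, D. Wang, *Uniqueness of Leray–Hopf weak solutions to the two-dimensional viscous primitive equations*, arXiv:2610.11339.

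[LT] J. Li, E. S. Titi, *Existence and uniqueness of weak solutions to viscous primitive equations for a certain class of discontinuous initial data*, SIAM J. Math. Anal. 49 (2017).

[LTW] J.-L. Lions, R. Temam, S. Wang, *New formulations of the primitive equations of atmosphere and applications*, and *On the equations of the large-scale ocean*, Nonlinearity 5 (1992).

[TM] T. Tachim Medjo, *On the uniqueness of $z$-weak solutions of the three-dimensional primitive equations of the ocean*, Nonlinear Anal. Real World Appl. 11 (2010).
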